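\documentclass[a4paper, 11pt, reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\od}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pd}{\partial}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Self-Similar Blowup in Energy Supercritical Abelian Gauge Theory}
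\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Maxwell-Klein-Gordon equations, with any mass, develop singularities in finite time from smooth compactly supported data in all sufficiently high space dimensions. The singularity is described by an analytic self-similar solution of the massless equations. In spherical symmetry this solution is stable up to finitely many directions, and the evolution stays smooth outside the future light cone of the blowup point. As a consequence, the Yang-Mills equation in high dimensions has smooth self-similar blowup for every compact non-abelian gauge group, including $\mathrm{SU}(2)$ and $\mathrm{SU}(3)$. The profile has an almost neutral core that reflects the charged field, and smoothness across the light cone selects a zero of the Airy function.
\end{abstract}
\maketitle
\tableofcontents

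\section{Introduction}
The subject of this paper is singularity formation in gauge theories above the energy-critical dimension. We show that the simplest such theory, the electrodynamics of one charged scalar field, breaks down from smooth data. From this we obtain self-similar blowup in Yang-Mills theory for all compact non-abelian gauge groups.

\subsection{Motivation and related research}
On Minkowski space $\RR^{1,d}$ with signature $(-,+,\ldots,+)$, let $\phi$ be a complex scalar field and $A$ a real one-form. Put $D_\mu=\pd_\mu+\ii A_\mu$ and $F_{\mu\nu}=\pd_\mu A_\nu-\pd_\nu A_\mu$. The \emph{Maxwell-Klein-Gordon equations} with mass $m\geq0$ are
\begin{equation}
\label{MKG}
D^\mu D_\mu\phi=m^2\phi\,,\qquad \pd^\mu F_{\mu\nu}=\Im(\overline{\phi}D_\nu\phi)\,.
\end{equation}
They are invariant under the gauge transformations $(\phi,A)\mapsto(\ee^{\ii\Theta}\phi,A-\od\Theta)$ and conserve the positive energy
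\begin{equation*}
\frac12\int_{\RR^d}\Big(\sum_{\mu<\nu}F_{\mu\nu}^2+\sum_\mu|D_\mu\phi|^2+m^2|\phi|^2\Big)\dd x\,.
\end{equation*}
Their non-abelian relative is the \emph{Yang-Mills equation}
\begin{equation}
\label{YM}
\pd^\mu\mathcal{F}_{\mu\nu}+[\mathcal{A}^\mu,\mathcal{F}_{\mu\nu}]=0\,,\qquad \mathcal{F}_{\mu\nu}=\pd_\mu\mathcal{A}_\nu-\pd_\nu\mathcal{A}_\mu+[\mathcal{A}_\mu,\mathcal{A}_\nu]\,,
\end{equation}
for a one-form $\mathcal{A}$ with values in the Lie algebra of a compact group. For $m=0$ the two systems have the same scaling. They are energy-critical in four space dimensions and supercritical in five or more. In three dimensions both are globally regular, by the work of D.~Eardley and V.~Moncrief \cite{EM}.

\medskip
In higher dimensions, the known singularities all belong to the non-abelian theory. In the critical case, J.~Krieger, W.~Schlag and D.~Tataru \cite{KST} and P.~Rapha\"el and I.~Rodnianski \cite{RR} constructed solutions of \eqref{YM} that concentrate an instanton. In the supercritical case, self-similar solutions were found by T.~Cazenave, J.~Shatah and A.~S.~Tahvildar-Zadeh \cite{CST}, and in closed form by P.~Bizo\'n \cite{B} and by P.~Biernat and P.~Bizo\'n \cite{BB}. The explicit profile is stable under equivariant perturbations in the backward light cone \cite{D,CDGH,G}. R.~Donninger and M.~Ostermann \cite{DO1,DO2} extended this to regions that approach the future light cone of the singularity. All these profiles come from the $\mathrm{SO}(d)$-equivariant ansatz with $d\geq5$, which produces a scalar equation with a double-well potential. They need a gauge algebra that contains $\mathfrak{so}(5)$, and this excludes the gauge groups $\mathrm{U}(1)$, $\mathrm{SU}(2)$, $\mathrm{SU}(3)$ of particle physics. It is thus natural to ask whether self-similar blowup is a feature of this particular ansatz or of supercritical gauge theory as such.

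\medskip
The abelian theory is the sharpest test, because all evidence so far has pointed towards regularity. S.~Klainerman and M.~Machedon \cite{KM} proved global well-posedness of the massless system \eqref{MKG} in the energy space for $d=3$. For $d=4$, small data were treated by J.~Krieger, J.~Sterbenz and D.~Tataru \cite{KStT}. Large data were treated by S.-J.~Oh and D.~Tataru \cite{OT} and by J.~Krieger and J.~L\"uhrmann \cite{KL}. In contrast to Yang-Mills, every finite energy solution is global and scatters, so the equation behaves like a defocusing one. For $d\geq6$, I.~Rodnianski and T.~Tao \cite{RT} proved global regularity for data that are small in the critical Sobolev norm. To our knowledge, it has been open in every dimension $d\geq5$ whether large smooth data can lead to a singularity.

\medskip
The closest results concern defocusing equations with a pointwise nonlinearity. T.~Tao \cite{T} obtained blowup for a wave system with a specially designed potential. F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS} obtained blowup for the Schr\"odinger equation from imploding fluids. This approach was carried over to complex-valued wave equations by F.~Shao, D.~Wei and Z.~Zhang \cite{SWZ1} and by T.~Buckmaster and J.~Chen \cite{BC}. For the real-valued wave equation with large powers, and for an account of recent self-similar and discretely self-similar examples, see \cite{SWZ2}. Our mechanism is different. It involves no fluid limit and no computer assistance, and it uses the Coulomb field in an essential way.

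\subsection{Statement of the main results}
By \emph{radial data} we mean a pair of radial functions $\phi_0,\phi_1\in C^\infty(\RR^d,\CC)$. It determines Cauchy data for \eqref{MKG} at $t=0$ through
\begin{equation*}
\phi=\phi_0\,,\qquad D_0\phi=\phi_1\,,\qquad A_j=0\,,\qquad F_{j0}=E_j\,,
\end{equation*}
where $E$ is the unique smooth radial vector field with $\operatorname{div}E=\Im(\overline{\phi_0}\phi_1)$. Smooth solutions are unique up to gauge in domains of dependence. For $T>0$, set
\begin{equation*}
\Gamma_T=\{(t,x)\mid 0\leq t<T,\ |x|\leq T-t\}\,,\qquad \Omega_T=\{(t,x)\mid 0\leq t<T+|x|\}\,.
\end{equation*}
These are the backward light cone of $(T,0)$ and the complement of its future light cone in $\{t\geq0\}$.

\begin{theorem}[Blowup]
\label{ThmBlowup}
There is a $d_0\in\NN$ with the following property. For every $d\geq d_0$ and every $m\geq0$ there exist $T>0$ and radial data with $\phi_0,\phi_1,E\in C_c^\infty(\RR^d)$ such that the solution of \eqref{MKG} is smooth in $\Omega_T$ and
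\begin{equation*}
\lim_{t\nearrow T}\,(T-t)|\phi(t,0)|\in(0,\infty)\,.
\end{equation*}
\end{theorem}

Since $|\phi|$ is gauge invariant, the singularity cannot be removed by a change of gauge. It is described by the following profiles. Let $\BB\subset\RR^d$ be the open unit ball and let $-\alpha_1>-\alpha_2>\ldots$ be the zeros of the Airy function $\Ai$.

\begin{theorem}[Self-similar profiles]
\label{ThmProfile}
Let $j\in\NN$. For all sufficiently large $d$ there are radial real-analytic functions $f:\overline{\BB}\to\CC\setminus\{0\}$ and $g:\overline{\BB}\to(0,\infty)$ such that
\begin{equation}
\label{Profile}
\phi_T^*(t,x)=\frac{1}{T-t}f\Big(\frac{x}{T-t}\Big)\,,\qquad A_T^*(t,x)=-\frac{1}{T-t}g\Big(\frac{x}{T-t}\Big)\dd t
\end{equation}
solves \eqref{MKG} with $m=0$ in $\Gamma_T$, for every $T>0$. Moreover,
\begin{equation}
\label{Asymptotics}
g|_{\pd\BB}=\frac{d^{5/3}}{2^{1/3}\sqrt3\,\alpha_j}\big(1+o(1)\big)\qquad\text{as }d\to\infty\,.
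\end{equation}
\end{theorem}

For the next statement let $\HH^k=H^k_\rad(\BB,\CC)\times H^{k-1}_\rad(\BB,\CC)$, regarded as a real Banach space with norm $\|\cdot\|_k$. To a solution in $\Gamma_T$ we associate
\begin{equation}
\label{Similarity}
\mathbf{u}(\tau)(\xi)=\big((T-t)\phi,\,(T-t)^2D_0\phi\big)(t,x)\,,\qquad \tau=\log\frac{T}{T-t}\,,\quad \xi=\frac{x}{T-t}\,.
\end{equation}
The solution \eqref{Profile} corresponds to $\mathbf{u}^*=(f,\ \xi\cdot\nabla f+f-\ii gf)$.

\begin{theorem}[Stability with finite codimension]
\label{ThmStability}
Fix a dimension and a profile from Theorem \ref{ThmProfile}, and an integer $k>\frac d2+1$. There are constants $\delta_0,\varepsilon,C>0$ and a finite-dimensional real subspace $Y\subset C^\infty_\rad(\overline{\BB},\CC)^2$ such that the following holds. Let $T>0$, $m\geq0$ and $\mathbf{f}\in C^\infty_\rad(\overline{\BB},\CC)^2$ satisfy
\begin{equation*}
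\delta\coloneqq\|\mathbf{f}\|_k+(mT)^2\leq\delta_0\,.
\end{equation*}
Then there is a $\mathbf{y}\in Y$, depending Lipschitz continuously on $\mathbf{f}$ and with $\|\mathbf{y}\|_k\leq C\delta$, such that all radial data with
\begin{equation*}
\big(T\phi_0(T\,\cdot),\,T^2\phi_1(T\,\cdot)\big)=\mathbf{u}^*+\mathbf{f}+\mathbf{y}\qquad\text{on }\overline{\BB}
\end{equation*}
have a smooth solution in $\Omega_T$. In a suitable gauge in $\Gamma_T$, it satisfies
\begin{equation*}
\|\mathbf{u}(\tau)-\mathbf{u}^*\|_k\leq C\delta\,\ee^{-\varepsilon\tau}\qquad\text{for all }\tau\geq0\,.
\end{equation*}
\end{theorem}

\begin{theorem}[Yang-Mills with an arbitrary gauge group]
\label{ThmYM}
Let $n\geq d_0+1$ and let $G$ be a compact Lie group with non-abelian Lie algebra. Then \eqref{YM} on $\RR^{1,n}$ has a solution that is real-analytic in the backward light cone $\Gamma_T$, is homogeneous of degree $-1$ in $(T-t,x)$, and satisfies $|\mathcal{F}(t,0)|=c\,(T-t)^{-2}$ with $c>0$. Its data at $t=0$ extend to smooth finite energy data on $\RR^n$ that satisfy the constraint equation. The evolution of these data blows up no later than at time $T$.
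\end{theorem}

\begin{remark}
The function $g$ is gauge invariant: it is the value of $A_T^*+\od\arg\phi_T^*$ on the scaling vector field $(t-T)\pd_t+x\cdot\nabla$. By \eqref{Asymptotics}, the number of inequivalent profiles tends to infinity with $d$.
\end{remark}

\begin{remark}
In the gauge $A_0(t,0)=0$ we have $\phi_T^*(t,0)=f(0)(T-t)^{-1+\ii g(0)}$, so the phase rotates infinitely often before the blowup. Rescaling $T$ gives blowup with arbitrarily small energy when $m=0$. This is consistent with \cite{RT}, since the critical norm is not small.
\end{remark}

\begin{remark}
Our proof does not give an explicit value of $d_0$, and the dimensions $5\leq d<d_0$ remain open. We do not determine the dimension of $Y$, and Theorem \ref{ThmStability} concerns radial perturbations only.
\end{remark}

\subsection{Notation and coordinate systems}
We write $N=d-1$ and $\kappa=\frac{N-2}{2}$. In Sections \ref{SecHyp} to \ref{SecMatch}, the index $j$ is fixed and $N$ is large. There, $o(1)$ refers to $N\to\infty$ and is uniform in the remaining parameters, and the implicit constants in $\lesssim$ and $\simeq$ do not depend on $N$. In Section \ref{SecStab} the dimension is fixed.

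Besides the similarity coordinates \eqref{Similarity}, we use \emph{hyperbolic coordinates}
\begin{equation*}
T-t=\ee^\sigma\cosh r\,,\qquad |x|=\ee^\sigma\sinh r
\end{equation*}
in the interior of the backward light cone. The Minkowski metric becomes
\begin{equation*}
\ee^{2\sigma}\big(-\od\sigma^2+\od r^2+\sinh^2r\,g_{\mathbb{S}^N}\big)\,.
\end{equation*}
The cone itself lies at $r=\infty$, and $y=\ee^{-2r}=\frac{1-|\xi|}{1+|\xi|}$ is an analytic coordinate across it.

\subsection{Strategy of the proof}
As in \cite{CST}, self-similar solutions satisfy an ordinary differential equation on hyperbolic space. Here the unknowns are a complex amplitude $\psi$ and an electrostatic potential $V$. The solutions that are regular at the centre form a two-parameter family, and smoothness across the light cone imposes two real conditions. We solve these conditions with the dimension as a large parameter.
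\begin{itemize}
\item\textbf{\emph{The exterior.}} Outside a small radius $r_0\simeq N^{-2/3}$ the scalar field is tiny and $V$ is almost constant. We place $r_0$ at the turning point of the equation for $\psi$. A fixed point argument in a complex half-plane shows that the solution which is smooth across the light cone looks like a rotated Airy function near $r_0$.
\item\textbf{\emph{The core.}} For $r<r_0$ the scalar field is large and almost constant, and it screens the potential. The transition takes place in a boundary layer that is much thinner than the Airy scale. We tune the core so that the field leaves this layer critically damped. A convexity argument then shows that the layer acts as a Dirichlet wall.
\item\textbf{\emph{Matching.}} It remains to make the Airy function vanish at the wall. This determines the two parameters, and the Poincar\'e-Miranda theorem absorbs the errors.
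\item\textbf{\emph{Stability.}} The linearized evolution has only finitely many non-decaying directions. A Lyapunov-Perron argument then handles both the perturbation and the mass term.
\end{itemize}
Zeros of the Airy function are familiar from the resonances of convex obstacles \cite{SZ} and from quasinormal modes of black holes in large dimension \cite{ET}. In our setting the obstacle is produced by the nonlinearity. The last step follows the semigroup approach of \cite{D,DO1}.

\section{The equations in hyperbolic coordinates}
\label{SecHyp}
\subsection{Self-similar solutions}
Let $m=0$ and insert
\begin{equation}
\label{Ansatz}
\phi=\ee^{-\sigma}\psi(r)\,,\qquad A=V(r)\dd\sigma
\end{equation}
into \eqref{MKG}. The wave operator is $\ee^{-2\sigma}(-\pd_\sigma^2-N\pd_\sigma+\pd_r^2+N\coth r\,\pd_r)$, and $D_\sigma$ acts on $\phi$ as multiplication by $-1+\ii V$. The Klein-Gordon equation and the $\sigma$- and $r$-components of Maxwell's equations become
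\begin{align}
\label{KG}
\psi''+N\coth r\,\psi'&=-(V^2+N-1-2\ii\kappa V)\psi\,,\\
\label{Gauss}
V''+N\coth r\,V'&=|\psi|^2V\,,\\
\label{Ampere}
2\kappa V'&=\Im(\overline{\psi}\psi')\,.
\end{align}
The angular components hold trivially.

\begin{lemma}
\label{LemRegular}
For prescribed values $\psi(0)>0$ and $V(0)>0$, Eqs.~\eqref{KG}, \eqref{Gauss} have a unique $C^2$ solution with $\psi'(0)=V'(0)=0$. It is even and analytic, exists for all $r\geq0$, depends continuously on $\psi(0),V(0)$, and satisfies \eqref{Ampere}. Moreover, $V>0$, $V'>0$ and $\psi\neq0$ for $r>0$.
\end{lemma}
\begin{proof}
For $w=(\Re\psi,\Im\psi,V)$ the problem has the form
\begin{equation*}
w(r)=w(0)+\int_0^r\sinh^{-N}r'\int_0^{r'}\sinh^Nr''\,\mathcal{P}(w(r''))\dd r''\dd r'
\end{equation*}
with a polynomial $\mathcal{P}$. The right-hand side is a contraction on a short interval, and also on even holomorphic functions in a small disc. This settles the local statements.

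From $(\sinh^Nr\,V')'=\sinh^Nr\,|\psi|^2V$ we get $V>0$ and $V'>0$. Hence $H=|\psi|^2+|\psi'|^2/V^2$ satisfies $H'\leq\big(2\kappa+\frac{N-1}{V(0)}\big)H$. So $\psi$ is locally bounded, \eqref{Gauss} is a linear equation for $V$ with locally bounded coefficients, and the solution is global.

Finally, $\sinh^Nr\,(2\kappa V'-\Im(\overline{\psi}\psi'))$ is constant by \eqref{KG}, \eqref{Gauss} and vanishes at $r=0$. This gives \eqref{Ampere}, and thus $\psi\neq0$.
\end{proof}

We call these the \emph{regular solutions}. The function $\chi=\sinh^{N/2}r\,\psi$ satisfies
\begin{equation}
\label{Chi}
\chi''=q(r,V)\chi\,,\qquad q(r,V)=(\kappa+\ii V)^2+\frac{N(N-2)}{4\sinh^2r}\,.
\end{equation}
Let $p=\chi'/\chi$. By \eqref{Ampere} we have $\Im p=2\kappa V'/|\psi|^2>0$ for $r>0$. This yields the closed system
\begin{equation}
\label{Reduced}
p'+p^2=q(r,V)\,,\qquad V''+N\coth r\,V'=\frac{2\kappa V}{\Im p}\,V'\,.
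\end{equation}

\begin{lemma}
\label{LemSmooth}
Suppose that for a regular solution, $p$ and $V$ are holomorphic functions of $y=\ee^{-2r}$ near $y=0$, and that $p(\infty)=\kappa+\ii V(\infty)$. Put $\Theta(r)=-\int_0^rV(r')\tanh r'\dd r'$ and, for $|\xi|=\tanh r$,
\begin{equation*}
f(\xi)=\ee^{\ii\Theta(r)}\cosh r\,\psi(r)\,,\qquad g(\xi)=V(r)\,.
\end{equation*}
Then $f,g$ are real-analytic on $\overline{\BB}$, $f$ has no zeros, $g>0$, and \eqref{Profile} solves \eqref{MKG} with $m=0$ in $\Gamma_T$.
\end{lemma}
\begin{proof}
Since $\sigma=\log(T-t)-\log\cosh r$, the gauge transformation with $\Theta$ turns \eqref{Ansatz} into \eqref{Profile}. Both $f$ and $g$ are even analytic functions of $r$, so they are analytic in $\BB$. Furthermore,
\begin{equation*}
\frac{\od}{\od r}\log f=p-\frac N2\coth r+(1-\ii V)\tanh r
\end{equation*}
is holomorphic in $y$ and vanishes at $y=0$, because $\kappa-\frac N2+1=0$. Hence $\log f$ is holomorphic in $y$ near $y=0$, and so is $g$. The equations hold on $\Gamma_T$ by continuity.
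\end{proof}

\subsection{The turning point}
Fix $j\in\NN$ and put
\begin{equation*}
a_*=\alpha_j\ee^{\ii\pi/3}\,,\qquad I=[\Im a_*-1,\Im a_*+1]\,.
\end{equation*}
Since $\alpha_1>2.33$, we have $I\subset(1,\infty)$. For $\eta\in I$ we introduce the scales
\begin{equation}
\label{Scales}
\lambda=(2N)^{-1/3}\,,\qquad r_0=2^{1/3}N^{-2/3}\eta\,,\qquad \ell=\frac{r_0}{N\lambda}\simeq N^{-4/3}\,,\qquad r_1=r_0+K\ell\,.
\end{equation}
The constant $K\geq8$ depends only on $j$ and is fixed in Proposition \ref{PropOuter}. For a number $\omega>0$ we split
\begin{equation*}
\ell^2q(r,\omega)=a(\omega)-U(r)\,,\qquad a(\omega)=\ell^2q(r_0,\omega)\,,\qquad U(r)=M\Big(1-\frac{\sinh^2r_0}{\sinh^2r}\Big)\,,
\end{equation*}
where $M=\frac{\ell^2N(N-2)}{4\sinh^2r_0}=\frac{1+o(1)}{4\lambda^2}$. Since $\ell/r_0=2\lambda^2$, we have $2M\ell\coth r_0\to1$, and
\begin{equation}
\label{ULimit}
U(r_0+\ell s)\to s\qquad\text{locally uniformly in }s\in\CC\,.
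\end{equation}
In terms of $\nu=r_0\omega/N$, a direct computation gives
\begin{equation}
\label{aFormula}
\Re a(\omega)=\lambda^{-2}\big(\tfrac14-\nu^2+O(N^{-1})\big)\,,\qquad \Im a(\omega)=2\kappa\omega\ell^2=2\big(1-\tfrac2N\big)\nu\eta\,.
\end{equation}
In particular, if $\Re a(\omega)$ stays bounded, then $\nu=\frac12+o(1)$ and $\Im a(\omega)=\eta+o(1)$.

The limit equation near $r_0$ is therefore
\begin{equation}
\label{Airy}
X''(s)=(a-s)X(s)\,.
\end{equation}
We need two of its solutions. The first is $\mathsf{A}_a(s)=\Ai(\ee^{-\ii\pi/3}(s-a))$. Up to a factor, it is the only solution that tends to zero as $s\to\infty$ upwards along a vertical line. It has no zeros in $\Re s>\Re a$, because the zeros of $\Ai$ are negative. These zeros are also simple; see \cite[Chapter 11]{O} for all of this. The second solution is $\mathsf{D}_a$, defined by $\mathsf{D}_a(0)=0$ and $\mathsf{D}_a'(0)=1$. If $\Im a>0$, then $\mathsf{D}_a(K)\neq0$, since
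\begin{equation*}
\Im\big(\overline{\mathsf{D}_a}\mathsf{D}_a'\big)(K)=\Im a\int_0^K|\mathsf{D}_a|^2\dd s>0\,.
\end{equation*}

\section{Solutions that are smooth across the light cone}
\label{SecOuter}
On the real axis, the solution we are looking for is the exponentially dominant one as $r\to\infty$. It therefore cannot be singled out by a decay condition. Instead, we work in the half-plane $\Pi=\{r\in\CC\mid\Re r\geq r_1\}$.

Let $\mathfrak{A}$ be the algebra of bounded continuous $\ii\pi$-periodic functions on $\Pi$ that are holomorphic in the interior, with the supremum norm $\|\cdot\|$. These are the holomorphic functions of $y=\ee^{-2r}$ in a disc that are continuous up to the boundary. In particular, they have a value at $r=\infty$, and their norm is attained on the segment
\begin{equation*}
\Sigma=\{r_1+\ii\tau\mid|\tau|\leq\tfrac\pi2\}\,.
\end{equation*}
We write $P^*(r)=\overline{P(\overline{r})}$.

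\begin{proposition}
\label{PropOuter}
There is a $K\geq8$, depending only on $j$, such that the following holds for large $N$. Let
\begin{equation*}
\eta\in I\,,\qquad \omega>0\,,\qquad |a(\omega)|\leq|a_*|+2\,,\qquad 0\leq\omega'\leq\exp(-2N^{1/3})\,.
\end{equation*}
Then \eqref{Reduced} has a solution on $[r_1,\infty)$ with $V(r_1)=\omega$, $V'(r_1)=\omega'$ and $\Im p>0$. It extends to a pair $p,V\in\mathfrak{A}$ with $\|V-\omega\|\leq1$ and $p(\infty)=\kappa+\ii V(\infty)$. The value $p_{\mathrm{out}}\coloneqq p(r_1)$ depends continuously on $(\eta,\omega,\omega')$, and with $a=a(\omega)$ we have
\begin{equation}
\label{OuterLimit}
\ell\,p_{\mathrm{out}}=\frac{\mathsf{A}_a'(K)}{\mathsf{A}_a(K)}+o(1)\,.
\end{equation}
\end{proposition}
\begin{proof}
We take $K\geq2|a_*|+8$ and let $N$ be large in terms of $K$. In this proof, the constants $C,c>0$ depend only on $j$. By \eqref{aFormula} we have $\kappa\omega\ell^2\leq C$.

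\medskip\noindent\emph{Step 1: The coefficients.}
On $\Pi$ we have $|\sinh r|\geq\sinh r_1$ and $|\coth r|\leq\coth r_1$. Hence $\Re U\geq U(r_1)=K+o(1)$ and $|\ell U'|\leq2M\ell\coth r_0\leq2$. So $\Re(U-a)\geq K/2$, and the principal root $P_0=\sqrt{U-a}\in\mathfrak{A}$ satisfies
\begin{equation}
\label{P0}
\Re P_0\geq\sqrt{\Re(U-a)}\geq\sqrt{K/2}\geq2\,,\qquad |\ell P_0'|\leq1\,.
\end{equation}
If $r=r_1+\ii\tau\in\Sigma$ and $|\tau|\geq r_1$, then $|\sinh r|^2=\sinh^2r_1+\sin^2\tau\geq\frac32\sinh^2r_0$. At such points $\Re U\geq M/3$, and thus
\begin{equation}
\label{P0far}
\Re P_0\geq cN^{1/3}\,.
\end{equation}

\medskip\noindent\emph{Step 2: The Riccati equation for a given potential.}
Let $\mathfrak{V}=\{V\in\mathfrak{A}\mid V^*=V,\ \|V-\omega\|\leq1\}$ and $V\in\mathfrak{V}$. With $p=\ii P/\ell$, the first equation in \eqref{Reduced} reads
\begin{equation}
\label{Riccati}
P^2-\ii\ell P'=U-a+\mathcal{E}[V]\,,\qquad \mathcal{E}[V]=\ell^2\big((\kappa+\ii\omega)^2-(\kappa+\ii V)^2\big)\,.
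\end{equation}
Both $\|\mathcal{E}[V]\|$ and the Lipschitz constant of $\mathcal{E}$ on $\mathfrak{V}$ are at most $C/N$. For $R=P-P_0$ we obtain
\begin{equation*}
2P_0R-\ii\ell R'=\ii\ell P_0'+\mathcal{E}[V]-R^2\,.
\end{equation*}
For $h\in\mathfrak{A}$, the equation $2P_0R-\ii\ell R'=h$ is solved by
\begin{equation*}
R(r)=(\mathcal{T}h)(r)\coloneqq\int_0^\infty\exp\Big(-2\int_0^\tau P_0(r+\ii\ell\tau')\dd\tau'\Big)h(r+\ii\ell\tau)\dd\tau\,.
\end{equation*}
The operator $\mathcal{T}$ maps $\mathfrak{A}$ to itself, with norm at most $\frac14$ by \eqref{P0}. Hence $R\mapsto\mathcal{T}(\ii\ell P_0'+\mathcal{E}[V]-R^2)$ is a contraction on the closed unit ball of $\mathfrak{A}$. We obtain a solution $P=P[V]$ of \eqref{Riccati} with
\begin{equation}
\label{PBounds}
\|P-P_0\|\leq1\,,\qquad \Re P\geq\tfrac12\Re P_0\,,\qquad \|P[V_1]-P[V_2]\|\leq\|V_1-V_2\|\,.
\end{equation}
At $r=\infty$ the derivative $P'$ vanishes, so $P(\infty)^2=\ell^2(V(\infty)-\ii\kappa)^2$. Since $\Re P>0$, we conclude
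\begin{equation}
\label{PInfinity}
P(\infty)=\ell\big(V(\infty)-\ii\kappa\big)\,,\qquad\text{that is,}\qquad p(\infty)=\kappa+\ii V(\infty)\,.
\end{equation}

\medskip\noindent\emph{Step 3: The potential.}
On the real axis, $2\kappa V/\Im p$ agrees with
\begin{equation*}
\Lambda[V]=\frac{4\kappa\ell V}{P+P^*}\in\mathfrak{A}\,.
\end{equation*}
We define $\widetilde{V}$ by
\begin{equation*}
\widetilde{V}(r_1)=\omega\,,\qquad \widetilde{V}'(r)=\omega'\exp\int_{r_1}^r\big(\Lambda[V](r')-N\coth r'\big)\dd r'\,.
\end{equation*}
By \eqref{PInfinity}, the integrand has the value $2\kappa-N=-2$ at infinity. Hence $\widetilde{V}'\in y\,\mathfrak{A}$, which gives $\widetilde{V}\in\mathfrak{A}$. Clearly $\widetilde{V}^*=\widetilde{V}$.

We estimate $\widetilde{V}'$ on $\Sigma$. By \eqref{P0}, \eqref{P0far} and \eqref{PBounds}, we have $|\Lambda|\leq CK^{-1/2}N^{4/3}$ on $\Sigma$, and $|\Lambda|\leq CN$ on the part where $|\tau|\geq r_1$. The real part of the exponent at $r_1+\ii\tau$ is at most
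\begin{equation*}
J(\tau)=\Big|\int_0^\tau|\Lambda(r_1+\ii\tau')|\dd\tau'\Big|-\frac N2\log\Big(1+\frac{\sin^2\tau}{\sinh^2r_1}\Big)\,.
\end{equation*}
Recall that $r_1\simeq N^{-2/3}$. There are three ranges:
\begin{align*}
J(\tau)&\leq CK^{-1/2}N^{4/3}|\tau|-cN^{7/3}\tau^2\leq CK^{-1}N^{1/3} &&\text{if }|\tau|\leq r_1\,,\\
J(\tau)&\leq CN^{2/3}-cN\leq0 &&\text{if }r_1\leq|\tau|\leq N^{-1/2}\,,\\
J(\tau)&\leq CN-cN\log N\leq0 &&\text{if }N^{-1/2}\leq|\tau|\leq\tfrac\pi2\,.
\end{align*}
We now fix $K$ so large that $J\leq N^{1/3}$. Then $|\widetilde{V}'|\leq\exp(-N^{1/3})$ on $\Sigma$, and therefore $\|\widetilde{V}-\omega\|\leq2\exp(-N^{1/3})$.

By \eqref{PBounds}, the map $V\mapsto\Lambda[V]$ has Lipschitz constant at most $CN^{4/3}$. Using $|\ee^{w_1}-\ee^{w_2}|\leq\max_i|\ee^{w_i}|\,|w_1-w_2|$, we see that $V\mapsto\widetilde{V}$ has Lipschitz constant at most $CN^{4/3}\exp(-N^{1/3})$. So it is a contraction on $\mathfrak{V}$, and its fixed point solves \eqref{Reduced}. After translating $\Pi$ by $-r_1$, both contractions depend continuously on $(\eta,\omega,\omega')$. The same is then true of $p_{\mathrm{out}}$.

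\medskip\noindent\emph{Step 4: The limit.}
It suffices to prove \eqref{OuterLimit} along a subsequence of any sequence of admissible parameters with $N\to\infty$. We may assume $a\to a_\infty$. By \eqref{ULimit}, \eqref{Riccati} and \eqref{PBounds}, the functions $s\mapsto P(r_0+\ell s)$ and their derivatives are locally bounded on $\{\Re s\geq K\}$. A subsequence converges locally uniformly to a function $P_\infty$ with
\begin{equation*}
P_\infty^2-\ii P_\infty'=s-a_\infty\,,\qquad \Re P_\infty\geq1\,.
\end{equation*}
Then $X(s)=\exp(\ii\int_K^sP_\infty)$ solves \eqref{Airy} with $a=a_\infty$, and $|X(K+\ii\tau)|\leq\ee^{-\tau}$ for $\tau\geq0$. Hence $X$ is a multiple of $\mathsf{A}_{a_\infty}$. Since $\ell\,p_{\mathrm{out}}\to\ii P_\infty(K)=X'(K)/X(K)$, this proves \eqref{OuterLimit}.
\end{proof}

\section{Solutions that are regular at the centre}
\label{SecInner}
We now resolve the boundary layer at $r_0$ by the variables
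\begin{equation*}
z=N\Big(\frac{r}{r_0}-1\Big)\,,\qquad u=\frac{r_0}{N}\psi\,,\qquad v=\frac{r_0}{N}V\,.
\end{equation*}
The centre is $z=-N$. The Airy variable is $s=(r-r_0)/\ell=\lambda z$, so $r_1$ corresponds to $z_1=K/\lambda$. A dot denotes $\pd_z$. Eqs.~\eqref{KG} and \eqref{Gauss} become
\begin{equation}
\label{Layer}
Lu=-(v^2-\ii\varepsilon_1v+\varepsilon_2)u\,,\qquad Lv=|u|^2v\,,\qquad L=\pd_z^2+r_0\coth r\,\pd_z\,,
\end{equation}
with
\begin{equation*}
\varepsilon_1=\frac{2\kappa r_0}{N}\lesssim N^{-2/3}\,,\qquad \varepsilon_2=\frac{(N-1)r_0^2}{N^2}\lesssim N^{-7/3}\,.
\end{equation*}
The coefficient $r_0\coth r$ is at least $1$ on $(-N,0]$ and at most $3$ on $[-\frac N2,0]$. It tends to $1$ uniformly on $[-z_*,z_1]$ for each fixed $z_*>0$.

\subsection{The core}
Let $\beta\in[\frac14,1]$, and let $\delta_*>0$ be a small absolute constant. Let $v_0$ be the solution of $Lv_0=\beta^2v_0$ that is regular at the centre and normalized by $v_0|_{z=0}=\delta_*$. It is positive and increasing. We denote by $(u,v)$ the regular solution of \eqref{Layer} with
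\begin{equation*}
u(-N)=\beta\,,\qquad v(-N)=v_0(-N)\,.
\end{equation*}
By Lemma \ref{LemRegular}, its values and derivatives at $z_1$ depend continuously on $(\beta,\eta)\in[\frac14,1]\times I$.

\begin{lemma}
\label{LemCore}
If $\delta_*$ is small and $N$ is large, then $v(0)\geq\delta_*/2$, and on $[-N,0]$
\begin{equation*}
|u-\beta|+|\dot u|\lesssim\ee^{z/300}+N^{-4/3}\,,\qquad v+\dot v\lesssim\ee^{z/300}\,.
\end{equation*}
\end{lemma}
\begin{proof}
The quotient $\mu=\dot v_0/v_0\geq0$ satisfies $\dot\mu=\beta^2-r_0\coth r\,\mu-\mu^2$. On $[-\frac N2,0]$ this gives $\dot\mu\geq\frac{3}{100}$ whenever $\mu\leq\frac1{100}$. So $\mu\geq\frac1{100}$ on $[1-\frac N2,0]$. Since $v_0$ is increasing, it follows that $v_0\leq\delta_*\ee^{z/300}$ on $[-N,0]$.

We use the following observation. Suppose that $\dot W\geq W>0$ on $(-N,0]$, that $\pd_z(W\dot h)=WH$, and that $W\dot h$ vanishes at $-N$. Then $|\dot h(z)|\leq\int_{-N}^z\ee^{z'-z}|H(z')|\dd z'$, and therefore
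\begin{equation}
\label{Volterra}
|h(z)-h(-N)|+|\dot h(z)|\leq\int_{-N}^z|H(z')|\dd z'\,.
\end{equation}

Assume that $|u|\leq2$ and $v\leq2v_0$ on some interval $[-N,z]$ with $z\leq0$. Applying \eqref{Volterra} with $W=\sinh^Nr$ and $h=u$ gives
\begin{equation*}
|u-\beta|+|\dot u|\leq C\big((\delta_*^2+N^{-2/3})\ee^{z/300}+N^{-4/3}\big)\,,
\end{equation*}
with $C$ independent of $\delta_*$. Next, $h=v/v_0$ satisfies the hypothesis with $W=v_0^2\sinh^Nr$ and $H=(|u|^2-\beta^2)h$. Hence
\begin{equation*}
|v/v_0-1|\leq C(\delta_*^2+N^{-1/3})\,.
\end{equation*}
For small $\delta_*$ and large $N$ these bounds improve the assumption. So they hold on $[-N,0]$, and $\frac12v_0\leq v\leq2v_0$ there. Finally, $\dot v\leq\int_{-N}^z\ee^{z'-z}|u|^2v\dd z'\leq4v$, because $v$ is increasing.
\end{proof}

\subsection{The boundary layer}
Consider a sequence of parameters with $N\to\infty$, and denote the solutions by $(u_N,v_N)$. By Lemma \ref{LemCore}, we can pass to a subsequence along which $(\beta,\eta)$ converges and $(u_N,v_N)$ converges in $C^1_{\mathrm{loc}}(-\infty,0]$. We denote the limit of the first parameter again by $\beta$. The limit $(u,v)$ solves
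\begin{equation}
\label{LimitLayer}
\ddot u+\dot u=-v^2u\,,\qquad \ddot v+\dot v=|u|^2v\,,
\end{equation}
and it satisfies
\begin{equation}
\label{LimitData}
v(0)>0\,,\qquad v,\dot v\geq0\,,\qquad |u-\beta|+|\dot u|+v+\dot v\lesssim\ee^{z/300}\quad\text{for }z\leq0\,.
\end{equation}

\begin{lemma}
\label{LemLayer}
Let $(u,v)$ satisfy \eqref{LimitLayer} and \eqref{LimitData} with $\beta\in[\frac14,1]$. Then $u$ is real, the solution exists on $\RR$, and $v$ is nondecreasing. Moreover:
\begin{enumerate}
\item If $\beta=\frac14$, then $v^2\leq\frac{17}{128}$ on $\RR$.
\item If $v\leq\frac12$ on $\RR$, then $u,\dot u,\dot v\to0$ and $v\to v_\infty\geq\beta$ as $z\to\infty$. In this case $\ee^{z/2}u$ is convex and has a positive derivative.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{LimitData} we have
\begin{equation}
\label{LimitIntegral}
\dot u(z)=-\int_{-\infty}^z\ee^{z'-z}v^2u\dd z'\,,\qquad \dot v(z)=\int_{-\infty}^z\ee^{z'-z}|u|^2v\dd z'\,.
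\end{equation}
Hence $|\Im u(z)|\leq\int_{-\infty}^zv^2|\Im u|\dd z'$, and $\Im u=0$ by Gr\"onwall's inequality. The second formula shows that $v$ stays nondecreasing. For $z\geq0$ the function $u^2+\dot u^2/v^2$ is then nonincreasing. So $u$ is bounded and the solution is global.

Consider an interval $(-\infty,z_*)$ on which $v\leq\frac12$. The function $\chi=\ee^{z/2}u$ satisfies $\ddot\chi=(\frac14-v^2)\chi$, and $\chi,\dot\chi>0$ near $-\infty$. So $\chi$ is positive and convex with $\dot\chi>0$ on the whole interval. Together with \eqref{LimitIntegral}, this gives
\begin{equation*}
0<u\leq\beta\,,\qquad -\tfrac12u<\dot u\leq0\,,\qquad 0\leq\dot v\leq\beta^2v\,.
\end{equation*}
Put $\widetilde u=u+\dot u\in(\frac12u,u]$ and $\widetilde v=v+\dot v\in[v,(1+\beta^2)v]$. Then $\pd_z\widetilde u=-v^2u$ and $\pd_z\widetilde v=u^2v$, so that
\begin{equation*}
u^2v^2\leq-\pd_z(\widetilde u^2)\leq2u^2v^2\,,\qquad 2u^2v^2\leq\pd_z(\widetilde v^2)\leq2(1+\beta^2)u^2v^2\,.
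\end{equation*}
Comparing the two and integrating from $-\infty$, we find
\begin{equation}
\label{LayerBounds}
\beta^2-\widetilde u^2\leq\widetilde v^2\leq2(1+\beta^2)\beta^2\,.
\end{equation}
For $\beta=\frac14$ the right-hand side equals $\frac{17}{128}<\frac14$. So $v$ never reaches $\frac12$, and the first claim follows.

If $v\leq\frac12$ on $\RR$, then $\pd_z\widetilde u\leq-v(0)^2\widetilde u$ for $z\geq0$. Thus $u$ and $\dot u$ tend to zero, and so does $\dot v$ by \eqref{LimitIntegral}. The lower bound in \eqref{LayerBounds} gives $v_\infty\geq\beta$.
\end{proof}

By continuous dependence, $(u_N,v_N)\to(u,v)$ in $C^1_{\mathrm{loc}}(\RR)$. The next lemma extends the control to the growing interval $[0,z_1]$.

\begin{lemma}
\label{LemTail}
Suppose that the limit satisfies $v\leq\frac12$. Then there are $C,\gamma>0$ such that, far enough along the subsequence,
\begin{equation}
\label{Tail}
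|u_N|+|\dot u_N|+\dot v_N\leq C\ee^{-\gamma z}\qquad\text{on }[0,z_1]\,.
\end{equation}
In particular, $v_N(z_1)\to v_\infty$. If $v_\infty=\frac12$, one can take $\gamma=\frac14$.
\end{lemma}
\begin{proof}
Both characteristic roots of $\ddot h+\dot h+v_\infty^2h=0$ are negative. Choose $\gamma\in(0,\frac14]$ such that they are less than $-\gamma$. For $v_\infty=\frac12$ there is a double root $-\frac12$, and we take $\gamma=\frac14$. By Gr\"onwall's inequality there are $\varepsilon_*,C_*>0$ with the following property. If the two coefficients of this equation are perturbed by complex functions of modulus at most $\varepsilon_*$, then every solution obeys
\begin{equation*}
(|h|+|\dot h|)(z)\leq C_*\ee^{-\gamma(z-z_*)}(|h|+|\dot h|)(z_*)\qquad\text{for }z\geq z_*\,.
\end{equation*}

Let $\varepsilon'>0$ be small. By Lemma \ref{LemLayer} there is a $z_*>0$ such that $|u_N|+|\dot u_N|+\dot v_N+|v_N-v_\infty|\leq\varepsilon'$ at $z_*$ for large $N$. As long as $z\leq z_1$ and $|v_N-v_\infty|\leq\varepsilon_*/4$, the first equation in \eqref{Layer} is a perturbation of the above type. Hence $|u_N|+|\dot u_N|\leq C_*\varepsilon'\ee^{-\gamma(z-z_*)}$.

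Since $r_0\coth r\geq\frac34$ on $[0,z_1]$, the second equation in \eqref{Layer} then gives $\dot v_N\leq C\varepsilon'\ee^{-\gamma(z-z_*)}$, with $C$ independent of $\varepsilon'$. So $|v_N-v_\infty|\leq C\varepsilon'$, which closes the bootstrap if $\varepsilon'$ is small. This proves \eqref{Tail}. The convergence of $v_N(z_1)$ follows by integrating $\dot v_N$ and using dominated convergence.
\end{proof}

\subsection{The Dirichlet wall}
For the regular solution with parameters $(\beta,\eta)$ we set
\begin{equation*}
\omega=V(r_1)\,,\qquad \omega'=V'(r_1)\,,\qquad p_{\mathrm{in}}=p(r_1)\,,\qquad b=\Re a(\omega)+\ii\eta\,.
\end{equation*}
These are continuous functions on $[\frac14,1]\times I$. Note that the number $\nu$ in \eqref{aFormula} equals $v(z_1)$.

\begin{proposition}
\label{PropInner}
As $N\to\infty$, the following statements hold.
\begin{enumerate}
\item Uniformly in $\eta\in I$, we have $\Re b\to+\infty$ for $\beta=\frac14$ and $\Re b\to-\infty$ for $\beta=1$.
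\item Uniformly on the set of parameters where $|b-a_*|\leq1$, we have
\begin{equation*}
a(\omega)=b+o(1)\,,\qquad 0<\omega'\leq\exp(-2N^{1/3})\,,\qquad \ell\,p_{\mathrm{in}}=\frac{\mathsf{D}_b'(K)}{\mathsf{D}_b(K)}+o(1)\,.
\end{equation*}
\end{enumerate}
\end{proposition}
\begin{proof}
It suffices to verify each claim along subsequences as in the previous subsection.

(1) For $\beta=\frac14$, Lemmas \ref{LemLayer} and \ref{LemTail} give $v_N(z_1)^2\to v_\infty^2\leq\frac{17}{128}$. For $\beta=1$, the second part of Lemma \ref{LemLayer} shows that $v$ exceeds $\frac12$ at some point. Since $v_N$ is increasing, $\liminf v_N(z_1)>\frac12$. In both cases the claim follows from \eqref{aFormula}.

(2) We may assume $b\to b_\infty$. By \eqref{aFormula} we have $v_N(z_1)\to\frac12$ and $a(\omega)\to b_\infty$. Monotonicity gives $v\leq\frac12$, so Lemma \ref{LemTail} applies with $v_\infty=\frac12$ and $\gamma=\frac14$. Because $z_1/4\geq2(2N)^{1/3}$, we get for large $N$
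\begin{equation*}
\omega'=(N/r_0)^2\,\dot v_N(z_1)\leq CN^{10/3}\ee^{-z_1/4}\leq\exp(-2N^{1/3})\,.
\end{equation*}

Now let $\chi_N=(\sinh r/\sinh r_0)^{N/2}u_N$. It converges in $C^1_{\mathrm{loc}}(\RR)$ to $\chi=\ee^{z/2}u$. By \eqref{Chi},
\begin{equation*}
\ddot\chi_N=\big(\lambda^2(a(\omega)-U)+e_N\big)\chi_N\,,\qquad e_N=\big(\tfrac{\varepsilon_1}{2}+\ii v_N\big)^2-\big(\tfrac{\varepsilon_1}{2}+\ii v_N(z_1)\big)^2\,.
\end{equation*}
On $[0,z_1]$ the function $a(\omega)-U$ is bounded. Moreover, $|e_N|\leq C\ee^{-z/4}$ by \eqref{Tail}, and $e_N\to\frac14-v^2$ pointwise. Consequently,
\begin{equation*}
\int_0^{z_1}(1+z)\big|\lambda^2(a(\omega)-U)+e_N\big|\dd z\leq C\,,
\end{equation*}
and Gr\"onwall's inequality yields $|\dot\chi_N|\leq C$ and $|\chi_N|\leq C(1+z)$ on $[0,z_1]$.

So the functions $X_N(s)=\lambda\chi_N(s/\lambda)$ are uniformly Lipschitz on $[0,K]$, and $X_N(0)\to0$. After passing to a subsequence, they converge uniformly to a function $X$. They satisfy
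\begin{equation*}
X_N'(s)=\dot\chi_N(0)+\int_0^{s/\lambda}e_N\chi_N\dd z+\int_0^s\big(a(\omega)-U(r_0+\ell s')\big)X_N(s')\dd s'\,.
\end{equation*}
For every $s>0$, the sum of the first two terms converges by dominated convergence to
\begin{equation*}
B=\dot\chi(0)+\int_0^\infty\big(\tfrac14-v^2\big)\chi\dd z\,.
\end{equation*}
By Lemma \ref{LemLayer} we have $B>0$. Using \eqref{ULimit}, we conclude that
\begin{equation*}
X(0)=0\,,\qquad X'(s)=B+\int_0^s(b_\infty-s')X(s')\dd s'\,,\qquad X_N'(K)\to X'(K)\,.
\end{equation*}
Thus $X=B\,\mathsf{D}_{b_\infty}$. Since $\Im b_\infty>0$, we have $X(K)\neq0$, and $\ell\,p_{\mathrm{in}}=X_N'(K)/X_N(K)$ has the asserted limit.
\end{proof}

\section{Construction of the blowup profile}
\label{SecMatch}
\begin{proof}[Proof of Theorem \ref{ThmProfile}]
The Wronskian $\mathsf{D}_a'\mathsf{A}_a-\mathsf{D}_a\mathsf{A}_a'$ is constant and equal to $\mathsf{A}_a(0)$. Hence, for $|a-a_*|\leq1$,
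\begin{equation*}
\frac{\mathsf{D}_a'(K)}{\mathsf{D}_a(K)}-\frac{\mathsf{A}_a'(K)}{\mathsf{A}_a(K)}=\frac{\Ai(-\ee^{-\ii\pi/3}a)}{\mathsf{D}_a(K)\mathsf{A}_a(K)}\eqqcolon(a-a_*)h(a)\,.
\end{equation*}
Since $-\ee^{-\ii\pi/3}a_*=-\alpha_j$ is a simple zero of $\Ai$, the function $h$ is holomorphic and $h(a_*)\neq0$. Choose $\varrho\in(0,1)$ such that $h$ has no zeros in $|a-a_*|\leq\varrho$. Let $\theta:\CC\to[0,1]$ be continuous, equal to $1$ for $|a-a_*|\leq\varrho/2$ and equal to $0$ for $|a-a_*|\geq\varrho$.

Let $N$ be large, and consider parameters $(\beta,\eta)$ with $|b-a_*|\leq\varrho$. By Proposition \ref{PropInner}, the triple $(\eta,\omega,\omega')$ is admissible in Proposition \ref{PropOuter} and determines a value $p_{\mathrm{out}}$. The two propositions show that the continuous function
\begin{equation*}
e=\frac{\ell\,(p_{\mathrm{in}}-p_{\mathrm{out}})}{h(b)}-(b-a_*)
\end{equation*}
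is $o(1)$ on this set of parameters. Therefore
\begin{equation*}
\mathcal{M}(\beta,\eta)=b-a_*+\theta(b)\,e
\end{equation*}
defines a continuous map $[\frac14,1]\times I\to\CC$.

Its real part is positive for $\beta=\frac14$ and negative for $\beta=1$, by Proposition \ref{PropInner}. Its imaginary part is $\eta-\Im a_*+o(1)$, so it has opposite signs at the two endpoints of $I$. By the Poincar\'e-Miranda theorem, a continuous map of a rectangle into the plane with these sign properties has a zero. At such a zero we have $|b-a_*|=o(1)$. Hence $\theta(b)=1$, and $\mathcal{M}=0$ means $p_{\mathrm{in}}=p_{\mathrm{out}}$.

For these parameters, the regular solution and the solution from Proposition \ref{PropOuter} both solve \eqref{Reduced}, with the same values of $p$, $V$ and $V'$ at $r_1$. So they coincide on $[r_1,\infty)$, and Lemma \ref{LemSmooth} provides the profile. Finally, $\nu=\frac12+o(1)$ and $\eta=\frac{\sqrt3}{2}\alpha_j+o(1)$ give
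\begin{equation*}
g|_{\pd\BB}=V(\infty)=\omega+O(1)=\frac{N}{2r_0}\big(1+o(1)\big)=\frac{N^{5/3}}{2^{1/3}\sqrt3\,\alpha_j}\big(1+o(1)\big)\,.\qedhere
\end{equation*}
\end{proof}

\section{Stability analysis of the blowup}
\label{SecStab}
We fix a dimension $d$, a profile $(f,g)$ from Theorem \ref{ThmProfile}, and an integer $k>\frac d2+1$.

\subsection{Formulation in similarity coordinates}
For radial fields with $A_j=0$ for $j=1,\ldots,d$, the system \eqref{MKG} is equivalent to
\begin{equation}
\label{Coulomb}
D_0^2\phi=\Delta\phi-m^2\phi\,,\qquad \Delta A_0=\Im(\overline{\phi}D_0\phi)\,.
\end{equation}
Indeed, the remaining equations read $\pd_t\nabla A_0=\Im(\overline{\phi}\nabla\phi)$. Both sides are smooth radial vector fields, and they have the same divergence by \eqref{Coulomb}, so they agree. We fix the residual gauge by $A_0(t,0)=-g(0)/(T-t)$.

For a radial function $h$, let $\Delta_0^{-1}h$ be the radial solution of $\Delta w=h$ with $w(0)=0$. It is obtained by solving the Dirichlet problem in $\BB$ and subtracting a constant. Thus $\Delta_0^{-1}:H^{l-1}_\rad(\BB)\to H^{l+1}_\rad(\BB)$ is bounded for $l\geq k-1$. In the variables \eqref{Similarity}, and with $\mu=(mT)^2$, Eq.~\eqref{Coulomb} becomes
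\begin{equation}
\label{Evolution}
\pd_\tau\mathbf{u}=\mathbf{L}_0\mathbf{u}+\ii\big(g(0)-\Delta_0^{-1}\Im(\overline{u_1}u_2)\big)\mathbf{u}-\mu\,\ee^{-2\tau}(0,u_1)\,,
\end{equation}
where
\begin{equation*}
\mathbf{L}_0\mathbf{u}=\big(u_2-\xi\cdot\nabla u_1-u_1,\ \Delta u_1-\xi\cdot\nabla u_2-2u_2\big)\,.
\end{equation*}
For $\mu=0$, the profile $\mathbf{u}^*$ is a stationary solution. The perturbation $\mathbf{w}=\mathbf{u}-\mathbf{u}^*$ satisfies
\begin{equation}
\label{Perturbation}
\pd_\tau\mathbf{w}=(\mathbf{L}_0+\mathbf{L}')\mathbf{w}+\mathbf{N}(\tau,\mathbf{w})\,,\qquad \mathbf{L}'\mathbf{w}=\ii g\,\mathbf{w}-\ii\,\Delta_0^{-1}\Im\big(\overline{u_1^*}w_2+\overline{w_1}u_2^*\big)\,\mathbf{u}^*\,.
\end{equation}
Here $\mathbf{N}$ consists of the quadratic and cubic terms and the mass term. Since $H^{k-1}(\BB)$ is an algebra, on the unit ball of $\HH^k$ we have
\begin{equation}
\label{NBounds}
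\|\mathbf{N}(\tau,\mathbf{0})\|_k\lesssim\mu\,\ee^{-2\tau}\,,\qquad
\|\mathbf{N}(\tau,\mathbf{w})-\mathbf{N}(\tau,\mathbf{w}')\|_k\lesssim\big(\|\mathbf{w}\|_k+\|\mathbf{w}'\|_k+\mu\big)\|\mathbf{w}-\mathbf{w}'\|_k\,.
\end{equation}

\subsection{Control of the linearized evolution}
By well-posedness of the free wave equation and finite speed of propagation, $\mathbf{L}_0$ generates a strongly continuous semigroup on each $\HH^l$. The operator $\mathbf{L}'$ is bounded on $\HH^l$ for $l\geq k-1$. So $\mathbf{L}_0+\mathbf{L}'$ generates a strongly continuous semigroup $\mathbf{S}$ on each of these spaces, and $\mathbf{S}$ preserves smoothness.

\begin{lemma}
\label{LemDichotomy}
There are numbers $0<\varepsilon_-<\varepsilon<\varepsilon_+<1$ and a bounded projection $\mathbf{P}$ of finite rank on $\HH^k$ with the following properties. It commutes with $\mathbf{S}$, the semigroup extends to a group on $\ran\mathbf{P}$, and for $\tau\geq0$
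\begin{equation*}
\|\mathbf{S}(\tau)(\mathbf{I}-\mathbf{P})\|\lesssim\ee^{-\varepsilon_+\tau}\,,\qquad \|\mathbf{S}(-\tau)\mathbf{P}\|\lesssim\ee^{\varepsilon_-\tau}\,.
\end{equation*}
\end{lemma}
\begin{proof}
Consider the seminorm
\begin{equation*}
|\mathbf{w}|_k^2=\sum_{|\alpha|=k-1}\int_\BB\big(|\nabla\pd^\alpha w_1|^2+|\pd^\alpha w_2|^2\big)\dd\xi
\end{equation*}
and the associated real inner product $(\cdot,\cdot)_k$. Note that $\|\mathbf{w}\|_k\simeq|\mathbf{w}|_k+\|\mathbf{w}\|_{k-1}$. For smooth $\mathbf{w}$, integration by parts gives
\begin{align*}
(\mathbf{L}_0\mathbf{w},\mathbf{w})_k&=\big(\tfrac d2-k-1\big)|\mathbf{w}|_k^2\\
&\quad+\sum_{|\alpha|=k-1}\int_{\pd\BB}\Big(\Re\big(\overline{\pd^\alpha w_2}\;\xi\cdot\nabla\pd^\alpha w_1\big)-\tfrac12|\nabla\pd^\alpha w_1|^2-\tfrac12|\pd^\alpha w_2|^2\Big)\leq-|\mathbf{w}|_k^2\,.
\end{align*}
As $g$ is real, the top order part of $(\ii g\mathbf{w},\mathbf{w})_k$ vanishes. The second term of $\mathbf{L}'$ is bounded from $\HH^{k-1}$ to $\HH^k$. Hence $(\mathbf{L}'\mathbf{w},\mathbf{w})_k\lesssim|\mathbf{w}|_k\|\mathbf{w}\|_{k-1}$. We integrate the resulting differential inequality and use that $\mathbf{S}$ is a semigroup on $\HH^{k-1}$. By density, we obtain for all $\mathbf{w}\in\HH^k$
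\begin{equation*}
\|\mathbf{S}(\tau)\mathbf{w}\|_k\leq C\ee^{-\tau}\|\mathbf{w}\|_k+C_\tau\|\mathbf{w}\|_{k-1}\,.
\end{equation*}

We now use Hennion's theorem \cite{H}. It states that if the powers of a bounded operator $S$ satisfy $\|S^nw\|\leq C\varrho^n\|w\|+C_n\|w\|'$, where the unit ball of $\|\cdot\|$ is precompact for the weaker norm $\|\cdot\|'$, then the essential spectral radius of $S$ is at most $\varrho$. The embedding $\HH^k\subset\HH^{k-1}$ is compact. So for each $\varrho>\ee^{-1}$, the complexification of $\mathbf{S}(1)$ has only finitely many spectral points of modulus at least $\varrho$, and these are eigenvalues of finite algebraic multiplicity.

Choose $\varepsilon\in(0,1)$ such that the circle of radius $\ee^{-\varepsilon}$ contains no spectrum. Let $\mathbf{P}$ be the Riesz projection onto the part of the spectrum outside this circle. It is real and commutes with $\mathbf{S}$. The two bounds follow from the spectral radius formula.
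\end{proof}

\subsection{Control of the nonlinear evolution}
Smooth functions are dense in $\HH^k$ and $\mathbf{P}$ has finite rank. So there is a finite-dimensional space $Y\subset C^\infty_\rad(\overline{\BB},\CC)^2$ such that $\mathbf{P}:Y\to\ran\mathbf{P}$ is bijective. Let $\mathbf{J}:\ran\mathbf{P}\to Y$ be its inverse.

\begin{proposition}
\label{PropNonlinear}
Let $\mathbf{f}$ be smooth and radial, and let $\delta=\|\mathbf{f}\|_k+\mu$ be sufficiently small. Then there is a $\mathbf{y}\in Y$ with $\|\mathbf{y}\|_k\lesssim\delta$, depending Lipschitz continuously on $\mathbf{f}$, such that \eqref{Perturbation} has a solution $\mathbf{w}\in C^\infty([0,\infty)\times\overline{\BB})^2$ with $\mathbf{w}(0)=\mathbf{f}+\mathbf{y}$ and $\|\mathbf{w}(\tau)\|_k\lesssim\delta\,\ee^{-\varepsilon\tau}$.
\end{proposition}
\begin{proof}
Let $\mathfrak{X}$ be the space of continuous maps $\mathbf{w}:[0,\infty)\to\HH^k$ for which the norm $\|\mathbf{w}\|_{\mathfrak{X}}=\sup_\tau\ee^{\varepsilon\tau}\|\mathbf{w}(\tau)\|_k$ is finite. We abbreviate $\mathbf{N}_{\mathbf{w}}(\tau)=\mathbf{N}(\tau,\mathbf{w}(\tau))$ and define
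\begin{align*}
\mathbf{y}(\mathbf{w})&=-\mathbf{J}\Big(\mathbf{P}\mathbf{f}+\int_0^\infty\mathbf{S}(-\tau')\mathbf{P}\mathbf{N}_{\mathbf{w}}(\tau')\dd\tau'\Big)\,,\\
\mathbf{K}(\mathbf{w})(\tau)&=\mathbf{S}(\tau)(\mathbf{I}-\mathbf{P})\big(\mathbf{f}+\mathbf{y}(\mathbf{w})\big)+\int_0^\tau\mathbf{S}(\tau-\tau')(\mathbf{I}-\mathbf{P})\mathbf{N}_{\mathbf{w}}(\tau')\dd\tau'\\
&\quad-\int_\tau^\infty\mathbf{S}(\tau-\tau')\mathbf{P}\mathbf{N}_{\mathbf{w}}(\tau')\dd\tau'\,.
\end{align*}
By Lemma \ref{LemDichotomy} and \eqref{NBounds}, on the unit ball of $\mathfrak{X}$ we have
\begin{align*}
\|\mathbf{y}(\mathbf{w})\|_k+\|\mathbf{K}(\mathbf{w})\|_{\mathfrak{X}}&\lesssim\delta+\|\mathbf{w}\|_{\mathfrak{X}}^2\,,\\
\|\mathbf{K}(\mathbf{w})-\mathbf{K}(\mathbf{w}')\|_{\mathfrak{X}}&\lesssim\big(\|\mathbf{w}\|_{\mathfrak{X}}+\|\mathbf{w}'\|_{\mathfrak{X}}+\mu\big)\|\mathbf{w}-\mathbf{w}'\|_{\mathfrak{X}}\,.
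\end{align*}
Hence $\mathbf{K}$ is a contraction on a small ball. Its fixed point $\mathbf{w}$ satisfies $\|\mathbf{w}\|_{\mathfrak{X}}\lesssim\delta$ and depends Lipschitz continuously on $\mathbf{f}$. The same holds for $\mathbf{y}=\mathbf{y}(\mathbf{w})$. By the definition of $\mathbf{y}$, the fixed point equation is Duhamel's formula
\begin{equation*}
\mathbf{w}(\tau)=\mathbf{S}(\tau)(\mathbf{f}+\mathbf{y})+\int_0^\tau\mathbf{S}(\tau-\tau')\mathbf{N}_{\mathbf{w}}(\tau')\dd\tau'\,.
\end{equation*}

The data $\mathbf{f}+\mathbf{y}$ are smooth. Since $\HH^k\subset L^\infty(\BB)^2$, the Moser product estimate gives $\|\mathbf{N}(\tau,\mathbf{w})\|_l\lesssim1+\|\mathbf{w}\|_l$ on the unit ball of $\HH^k$, for every $l\geq k$. By local well-posedness in $\HH^l$ and Gr\"onwall's inequality, $\mathbf{w}\in C([0,\infty),\HH^l)$ for all $l$. The equation then yields smoothness in $\tau$.
\end{proof}

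\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{ThmStability}]
Proposition \ref{PropNonlinear} gives a smooth solution in $\Gamma_T$ with the asserted estimate. It remains to extend it to $\Omega_T$. We pass to the temporal gauge $A_0=0$ by means of $\Theta=\int_0^tA_0\dd t'$, which is smooth in $\Gamma_T$ and does not change the data.

Let $t_n=T(1-(\frac23)^n)$. Suppose that a smooth radial solution in temporal gauge has been constructed on $[0,t_n]\times\RR^d$ and agrees with the given one in $\Gamma_T$. Lemma \ref{LemExterior} extends it to the region $\{t\geq t_n,\ |x|>t-t_n\}$. By the uniqueness statement of that lemma, the extension agrees with the solution in $\Gamma_T$, and with all earlier extensions, where they overlap. For $t_n\leq t\leq t_{n+1}$ we have $t-t_n<T-t$, so the new region and $\Gamma_T$ together cover the slab $[t_n,t_{n+1}]\times\RR^d$. We conclude by induction, since the union of all these regions is $\Omega_T$.
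\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBlowup}]
Choose $d_0$ such that Theorem \ref{ThmProfile} holds with $j=1$ for all $d\geq d_0$. Given $m\geq0$, we apply Theorem \ref{ThmStability} with $\mathbf{f}=\mathbf{0}$ and $T$ so small that $(mT)^2\leq\delta_0$. After shrinking $T$ if necessary, $\phi_0$ has no zeros in $\{|x|\leq T\}$.

Extend $\phi_0,\phi_1$ from this ball to radial functions in $C_c^\infty(\RR^d)$. Let $\zeta\geq0$ be a nonzero radial bump function, supported outside the closed ball and inside $\{\phi_0\neq0\}$. Replace $\phi_1$ by $\phi_1+\ii c\zeta\phi_0$, where $c\in\RR$ is chosen so that the total charge $\int\Im(\overline{\phi_0}\phi_1)\dd x$ vanishes. Then $E$ has compact support. The solution is smooth in $\Omega_T$, and by Sobolev embedding
\begin{equation*}
(T-t)|\phi(t,0)|=|u_1(\tau)(0)|\to|f(0)|>0\,.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmYM}]
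A non-abelian compact Lie algebra contains a copy of $\mathfrak{su}(2)$. So it contains elements with $[e_1,e_2]=e_3$, $[e_2,e_3]=e_1$ and $[e_3,e_1]=e_2$. Let $d=n-1$, write points of $\RR^n$ as $(x',x^n)$, and let $(\phi,A)=(\phi_T^*,A_T^*)$ be the solution \eqref{Profile} in the variables $(t,x')$. Put
\begin{equation*}
\mathcal{A}=A\,e_3+\Phi\dd x^n\,,\qquad \Phi=(\Re\phi)\,e_1+(\Im\phi)\,e_2\,.
\end{equation*}
We identify the span of $e_1,e_2$ with $\CC$, so that $[e_3,\cdot\,]$ is multiplication by $\ii$. For $\mu,\nu\leq d$ we then have $\mathcal{F}_{\mu\nu}=F_{\mu\nu}e_3$ and $\mathcal{F}_{\mu n}=D_\mu\phi$. The $n$-th component of \eqref{YM} is $D^\mu D_\mu\phi=0$. The other components read
\begin{equation*}
\pd^\mu F_{\mu\nu}\,e_3-[\Phi,D_\nu\phi]=\big(\pd^\mu F_{\mu\nu}-\Im(\overline{\phi}D_\nu\phi)\big)e_3=0\,.
\end{equation*}
So $\mathcal{A}$ solves \eqref{YM} for $|x'|\leq T-t$, and in particular in the backward light cone in $\RR^{1,n}$. It is analytic and homogeneous there. Its curvature does not vanish on the axis, since
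\begin{equation*}
D_0\phi_T^*(t,0)=(1-\ii g(0))f(0)(T-t)^{-2}\,.
\end{equation*}

Extend $\mathcal{A}_i$ and $\mathcal{E}_i=\mathcal{F}_{0i}$ at $t=0$ from the ball $\{|x|\leq T\}$ to functions in $C_c^\infty(\RR^n)$. The constraint error $H=\pd^i\mathcal{E}_i+[\mathcal{A}^i,\mathcal{E}_i]$ has compact support and vanishes in the ball. With $\rho=|x|$, we solve
\begin{equation*}
\pd_\rho\Psi+\frac{n-1}{\rho}\Psi+[\mathcal{A}_\rho,\Psi]=-H\,,\qquad \Psi=0\quad\text{for }\rho\leq T\,,
\end{equation*}
along rays. Then $\mathcal{E}_i+\Psi x_i/\rho$ satisfies the constraint. For large $\rho$, the function $\Psi$ is homogeneous of degree $1-n$, so the new data have finite energy. By finite speed of propagation, any smooth evolution of these data is gauge equivalent to $\mathcal{A}$ in the backward light cone. It therefore cannot be smooth on $[0,T]\times\RR^n$.
\end{proof}

\appendix
\section{Regularity away from the axis}
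Away from $x=0$, the radial system is a one-dimensional problem, and the energy controls it.

\begin{lemma}
\label{LemExterior}
Smooth radial Cauchy data for \eqref{MKG} on $\{t_0\}\times(\RR^d\setminus\{0\})$ that satisfy the Gauss constraint have a smooth radial solution in temporal gauge on $\{t\geq t_0,\ |x|>t-t_0\}$. This solution is unique in every characteristic trapezoid or triangle in the $(t,|x|)$-plane that is contained in this region and based at $t=t_0$.
\end{lemma}
\begin{proof}
Write $\rho=|x|$, $A=\alpha\dd\rho$ and $D_\rho=\pd_\rho+\ii\alpha$, and set
\begin{equation*}
\chi=\rho^{N/2}\phi\,,\qquad \chi_\pm=\pd_t\chi\pm D_\rho\chi\,,\qquad Q=\rho^N\pd_t\alpha\,,\qquad W=m^2+\frac{N(N-2)}{4\rho^2}>0\,.
\end{equation*}
The equations take the form of the semilinear first order system
\begin{align*}
(\pd_t\mp D_\rho)\chi_\pm&=(-W\pm\ii\rho^{-N}Q)\chi\,, & \pd_t\chi&=\tfrac12(\chi_++\chi_-)\,,\\
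\pd_tQ&=-\tfrac12\Im\big(\overline{\chi}(\chi_+-\chi_-)\big)\,, & \pd_t\alpha&=\rho^{-N}Q\,.
\end{align*}
It comes with the constraints $\chi_+-\chi_-=2D_\rho\chi$ and $\pd_\rho Q=-\Im(\overline{\chi}\pd_t\chi)$. Differentiation in $t$ shows that both are preserved. The characteristic speeds are $0$ and $\pm1$. Integration along characteristics gives local existence and uniqueness, and shows that a solution stays smooth as long as it stays bounded.

Every point of the region lies in a compact trapezoid
\begin{equation*}
\{t_0\leq t\leq t_1,\ \rho_0+(t-t_0)\leq\rho\leq\rho_1-(t-t_0)\}
\end{equation*}
with $\rho_0>0$, whose time slices have length at least one. The identity
\begin{equation*}
\pd_t\big(|\pd_t\chi|^2+|D_\rho\chi|^2+W|\chi|^2+\rho^{-N}Q^2\big)=2\,\pd_\rho\Re\big(\overline{\pd_t\chi}\,D_\rho\chi\big)
\end{equation*}
bounds $\pd_t\chi$, $D_\rho\chi$, $\chi$ and $Q$ in $L^2$ on these slices. Since $|\pd_\rho|\chi||\leq|D_\rho\chi|$ and $|\pd_\rho Q|\leq|\chi||\pd_t\chi|$, the functions $\chi$ and $Q$ are bounded. Integration along characteristics then bounds $\alpha$ and $|\chi_\pm|$. Hence the solution exists in the whole trapezoid.
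\end{proof}

\end{document}
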